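\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\wb}{\overline W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bet}{\boldsymbol\eta}
\newcommand{\bphi}{\boldsymbol\varphi}
\DeclareMathOperator*{\Res}{Res}

\begin{document}
\title{The Correlation Functions of the\\ Integrable Chiral Potts Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We calculate the pair correlation function of the integrable $N$-state chiral Potts model with positive Boltzmann weights, in the thermodynamic limit and at arbitrary separation. For two spins separated by $2R$ rapidity lines it is an explicit $NR$-fold contour integral. Every other local correlation is a finite sum of integrals of the same kind. No analyticity assumptions are made. The proof covers all temperatures below criticality for $N\le4$, and an explicit low-temperature range for each $N\ge5$. The correlations of the critical three-state Potts model follow as a limit.
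\end{abstract}

\section{Introduction}

The integrable chiral Potts model \cite{AMPTY,BPA} extends the Ising model to $N$ states per spin, at the price of rapidities lying on a curve of high genus. Its free energy was found by Baxter \cite{Bfree}. Its order parameter was conjectured in \cite{AMPT}, derived by Baxter under an analyticity assumption \cite{Border}, and obtained algebraically for the superintegrable chain \cite{ISTPG}. When Au-Yang and Perk constructed the large-$N$ limits of the model \cite{AP}, they listed the quantities known exactly. The pair correlation function is absent from that list, and as far as we know it has not been found since for any $N>2$.

By Baxter's $Z$-invariance argument \cite{BZ}, the correlation of two spins should be a universal function $g^{(r)}_{2R}$ of the $2R$ rapidities passing between them. Au-Yang and Perk proposed to calculate it from superintegrable eigenvectors, and carried this out for infinite separation \cite{AP11}. From short superintegrable chains, Fabricius and McCoy were led to expect an integral whose dimension grows linearly with $R$ \cite{FM}; a symmetry of these correlations was proved recently \cite{Zhu}. Multiple integrals are well known for the XXZ chain \cite{JMMN,KMT}, but their derivations use the difference property or a Bethe reference state, and the general chiral Potts model has neither. Separation of variables \cite{Skl} does apply \cite{GIPS}. With it, Grosjean, Maillet and Niccoli wrote the form factors on a finite lattice as sums of determinants whose size grows with the lattice \cite{GMN}.

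In this paper we obtain all local correlations of the infinite lattice. The results are (\ref{main}) for a general local operator and (\ref{pair}) for $g^{(r)}_{2R}$. They are proved for modulus $k$ in the range
\begin{equation}
k_N<k<1,\qquad k_2=k_3=k_4=0,\qquad k_N=\tanh(N/5)\quad\hbox{for }N\ge5,
\label{range}
\end{equation}
where $k=0$ is the critical point and $k=1$ is zero temperature. Thus the three- and four-state models are covered at all temperatures below criticality. For $N\ge5$ the formulae remain analytic down to $k=0$, but we have not proved them for $k\le k_N$.

Several of our tools are borrowed. The separated basis, its measure, and the reconstruction of local operators at zeros of the quantum determinant come from \cite{GIPS,GMN}. The quantum Hankel determinants of section \ref{sec-loc} are of the type introduced by Di Francesco and Kedem \cite{DFK}. The one-cut form of the $\tau_2$ eigenvalue is Baxter's \cite{Bfree,Border}, and the expansion of nested contours into strings follows the pattern of \cite{BC}. For the XXX chain, a thermodynamic limit within separation of variables was taken in \cite{NPT}. The new steps are to write the product of two spins as a ratio of two Hankel determinants, and to control the limit for cyclic representations.

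The plan is as follows. Section \ref{sec-model} defines the model and collects the known facts that we use. In section \ref{sec-loc} we express local operators through the separated variables, and in section \ref{sec-lim} we take the thermodynamic limit. The pair correlation function is given in section \ref{sec-pair}, followed by a discussion in section \ref{sec-dis}. Four technical points are left to the appendices.

\section{The Chiral Potts Model on a Cylinder}\label{sec-model}

\subsection{Boltzmann weights}

Let $\omega=\e^{2\pi\ii/N}$, $0<k<1$ and $k'=\sqrt{1-k^2}$. As in \cite{AP}, a rapidity $p$ is specified by a real number $\lambda_p$, through
\begin{gather}
\theta_p=\pi\lambda_p+\arcsin(k\sin\pi\lambda_p),\qquad
\phi_p=\pi\lambda_p-\arcsin(k\sin\pi\lambda_p),\nonumber\\
x_p=\e^{\ii\phi_p/N},\quad y_p=\e^{\ii(\theta_p+\pi)/N},\quad
\mu_p=\e^{\ii(\theta_p-\phi_p)/2N}\Big(\frac{\sin\theta_p}{\sin\phi_p}\Big)^{1/2N}.
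\end{gather}
We also put $t_p=x_py_p$, $\zeta_p=t_p^N=-\e^{2\pi\ii\lambda_p}$ and $w_p=\mu_p^N$, so that
\begin{equation}
kx_p^N=1-k'/w_p,\qquad ky_p^N=1-k'w_p.
\label{curve}
\end{equation}
The weights
\begin{equation}
W_{pq}(n)=\Big(\frac{\mu_p}{\mu_q}\Big)^{n}\prod_{j=1}^n\frac{y_q-x_p\omega^j}{y_p-x_q\omega^j},\qquad
\wb_{pq}(n)=(\mu_p\mu_q)^n\prod_{j=1}^n\frac{\omega x_p-x_q\omega^j}{y_q-y_p\omega^j}
\label{weights}
\end{equation}
have period $N$, satisfy the star-triangle equation \cite{BPA}, and are positive for $0<\lambda_q-\lambda_p<1$.

It is convenient to draw the lattice as a rhombic tiling, with spins on alternate vertices. To $p$ we assign the unit vector $\mathbf e_p=-\e^{\ii\pi\lambda_p}$. For $0<\lambda_q-\lambda_p<1$, the rhombus with vertices $0,\mathbf e_p,\mathbf e_p+\mathbf e_q,\mathbf e_q$ has weight $W_{pq}(\sigma_0-\sigma_{\mathbf e_p+\mathbf e_q})$ or $\wb_{pq}(\sigma_{\mathbf e_p}-\sigma_{\mathbf e_q})$, according to which diagonal carries the spins. The choice of base vertex does not matter, since
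\begin{equation}
W_{qp^*}(n)=\wb_{pq}(n),\qquad \wb_{qp^*}(n)=W_{pq}(-n),\qquad\lambda_{p^*}=\lambda_p+1.
\label{cross}
\end{equation}

\subsection{Expectation values}

A row is a periodic path with steps $\mathbf e_{p_1},\dots,\mathbf e_{p_{2L}}$, carrying the spin $\sigma_i$ after $2i$ steps. We write $x_j$ for $x_{p_j}$, and so on. Translating the row repeatedly by $\mathbf e_h$ sweeps out a cylinder, with transfer matrix
\begin{equation}
\mathsf T_{\sigma\sigma'}=\prod_{i=1}^L\sum_{s=1}^N
W_{p_{2i-1}h}(\sigma_{i-1}-s)\,\wb_{p_{2i}h}(\sigma_i-s)\,
\wb_{p_{2i-1}h}(s-\sigma'_{i-1})\,W_{p_{2i}h}(s-\sigma'_i).
\end{equation}
We assume throughout that
\begin{equation}
-1<\lambda_h<0,\qquad\lambda_h-1<\lambda_j<\lambda_h,
\label{phys}
\end{equation}
so that $\mathsf T$ has positive entries. In the limit $L\to\infty$, a fixed finite set of the $p_j$ is arbitrary. All others are equal to the background rapidity $o$, for which
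\begin{equation}
\lambda_o=-1,\qquad x_o=t_o=\e^{-\ii\pi/N},\qquad y_o=1,\qquad w_o=\sqrt{(1-k)/(1+k)}.
\end{equation}

The Perron--Frobenius vectors $\langle\Psi|$ and $|\Psi\rangle$ of $\mathsf T$ depend only on the bond variables $\sigma_{i-1}-\sigma_i$. Let $Z_i=\omega^{\sigma_{i-1}-\sigma_i}$, and let $S_i$ raise the $i$th bond variable by one, so that $Z_iS_i=\omega S_iZ_i$. We put
\begin{equation}
\Theta_R=Z_1\cdots Z_R=\omega^{\sigma_0-\sigma_R},\qquad
\langle O\rangle_L=\langle\Psi|O|\Psi\rangle/\langle\Psi|\Psi\rangle.
\end{equation}
Both vectors lie in the sector $\Theta_L=1$. Our aim is the limit of $\langle O\rangle_L$ for any operator $O$ on the first $R$ bonds.

We shall need the solution $w=w(\zeta)$ of
\begin{equation}
k^2\zeta=(1-k'w)(1-k'/w),\qquad w(\infty)=0.
\label{wdef}
\end{equation}
Its branch points are $(1\pm k')/(1\mp k')$. As its cut we take the circular arc $\cS$ that joins them through $\zeta_h$; for $\lambda_h=-\frac12$ this is a real segment. The arc avoids $(-\infty,0]$ and meets the unit circle only at $\zeta_h$. By continuity from $o$, we therefore have $w(\zeta_j)=w_j$ for all $j$. In particular, $w_iw_j\ne1$.

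\subsection{The $\tau_2$ matrix}

With $p=p_{2i-1}$ and $q=p_{2i}$, define\footnote{These are the weights of Table 1 in \cite{Border}, with $u=\omega t$, written in bond variables.}
\begin{gather}
\mathsf L_i(u)=\begin{pmatrix}y_py_q-uZ_i&-u\mu_q(y_p-\omega x_qZ_i)S_i^{-1}\\
\mu_pS_i(y_q-\omega x_pZ_i)&\mu_p\mu_q(\omega x_px_qZ_i-u)\end{pmatrix},\label{Lop}\\
T(u)=\mathsf L_1(u)\cdots\mathsf L_L(u)=\begin{pmatrix}A(u)&B(u)\\C(u)&D(u)\end{pmatrix}.\nonumber
\end{gather}
We use the following known facts.

First, $A(u)+D(u)$ commutes with $\mathsf T$ in the sector $\Theta_L=1$ \cite{BS,BBP}. We denote its eigenvalue on $|\Psi\rangle$ and $\langle\Psi|$ by $\tau(u)$. The coefficient of $u^L$ in this polynomial is $\tau_\infty=(-1)^L(1+\prod_j\mu_j)$.

Second, $T$ satisfies the six-vertex Yang--Baxter relation \cite{BS}. In particular, the $B(u)$ commute among themselves, as do the $D(u)$, and
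\begin{equation}
\omega(u-v)D(u)B(v)=(\omega u-v)B(v)D(u)+(1-\omega)vB(u)D(v).
\label{DB}
\end{equation}
The quantum determinant relation, which need only be checked for one bond, reads
\begin{equation}
\begin{pmatrix}D(u)&-B(u)\\-C(u)&A(u)\end{pmatrix}T(\omega u)=\Theta_L\,\delta(u),\qquad
\delta(u)=\omega^L\prod_{j=1}^{2L}\mu_j(t_j-u).
\label{qdet}
\end{equation}

Third, the averages $\cA(u^N)=\prod_{l=0}^{N-1}A(\omega^lu)$, and likewise $\cB,\cC,\cD$, are scalars. They are the entries of the product of the matrices obtained from (\ref{Lop}) by replacing $x,y,\mu,u$ by their $N$th powers and $\omega,Z,S$ by $1$ \cite{Tar,GIPS}. By (\ref{curve}), all these matrices have the eigenvectors $(w^{\mp1}-k',\,k)^{\rm T}$, where $w=w(\zeta)$ and $\zeta=u^N$. The eigenvalues of their product are
\begin{equation}
\alpha=\Big(\frac{k'}{k^2w}\Big)^{L}\prod_{j=1}^{2L}(1-ww_j),\qquad
\bar\alpha=\Big(\frac{k'}{k^2w}\Big)^{L}\prod_{j=1}^{2L}(w-w_j),
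\label{alpha}
\end{equation}
with $\alpha\bar\alpha=\prod_jw_j(\zeta_j-\zeta)$. Hence
\begin{equation}
\cC=-\frac{\cB}{\zeta}=\frac{kw}{1-w^2}\,(\alpha-\bar\alpha),\qquad
\cD=\bar\alpha+\frac{k'-w}{k}\,\cC.
\label{CD}
\end{equation}
Note that $\alpha$ has no zeros off $\cS$, while $\bar\alpha(\zeta_j)=0$. Thus $\cC(\zeta_j)\ne0$. At a zero of $\cC$ we have $\cA\cD=\alpha\bar\alpha\ne0$.

Finally, let $K_{l,l'}(u)$ be the determinant of a tridiagonal matrix with diagonal entries $\tau(\omega^iu)$, $l<i<l'$, in which the two entries linking $i$ and $i+1$ have product $\delta(\omega^iu)$. We set $K_{l,l}=0$ and $K_{l,l+1}=1$. The functional relation of \cite{BS,BBP,Btau} is then\footnote{It also follows from subsection \ref{sub-basis}: the two sides are polynomials of degree $L$ in $u^N$ that agree at $0$, at $\infty$ and at the zeros of $\cC$.}
\begin{equation}
K_{-1,N}(u)-\delta(u/\omega)\,K_{0,N-1}(u)=\alpha+\bar\alpha.
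\label{func}
\end{equation}

\section{Local Operators and Separated Variables}\label{sec-loc}

In this section $L$ is finite and $k$ is arbitrary in $(0,1)$.

\subsection{The separated basis}\label{sub-basis}

If all $p_j$ equal $o$, then (\ref{CD}) shows that $\cC$ has $L-1$ distinct nonzero roots $c_1,\dots,c_{L-1}$. The same is therefore true for generic values of the free rapidities. We assume this whenever we use the basis below. The resulting identities, and the locally uniform estimates of section \ref{sec-lim}, extend to all rapidities by continuity.

A common left eigenvector $\langle b,z|$ of the $B(u)$ has an eigenvalue of the form
\begin{equation}
b\,u\,P_z(u),\qquad P_z(u)=\prod_{a=1}^{L-1}(u-z_a),\qquad z_a^N=c_a,
\end{equation}
and comparison with (\ref{CD}) gives
\begin{equation}
b^N=(-1)^{NL}\,\frac{k'}{k}\Big(1-\prod_jw_j\Big).
\label{bN}
\end{equation}
If $v$ is a zero of this eigenvalue, (\ref{DB}) shows that $\langle b,z|D(v)$ is again an eigenvector, with the eigenvalue multiplied by
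\begin{equation}
\frac{u-\omega v}{\omega(u-v)}.
\label{shift}
\end{equation}
It is nonzero because $\cD(v^N)\ne0$. Also, $\Theta_L$ changes $b$ to $b/\omega$. Hence all $N^L$ possible eigenvalues occur, and they are simple.

Restricted to the sector $\Theta_L=1$, these eigenvectors give a basis $\langle z|$. We generate it from one vector with the commuting operators $D(v)$. Using (\ref{qdet}), we then have
\begin{equation}
\langle z|D(z_a)=d(z_a)\,\langle\dots,\omega z_a,\dots|,\qquad
\langle z|A(z_a)=\frac{\delta(z_a/\omega)}{d(z_a/\omega)}\,\langle\dots,z_a/\omega,\dots|,
\label{sov}
\end{equation}
with numbers $d(z)$ satisfying $\prod_ld(\omega^lz)=\cD(z^N)$.

\subsection{The current and its modes}

Fix $R$, and let $\Pi(u)=\prod_{j=1}^{2R}(t_j-u)$. We define
\begin{equation}
E(u)=B(u)^{-1}D(u)=D(\omega u)B(\omega u)^{-1},\qquad
E_n=-\sum_{\Pi(t)=0}\Res_{u=t}\frac{u^nE(u)}{\Pi(u)},
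\label{modes}
\end{equation}
for $0\le n<2R$. The second form of $E$ is (\ref{DB}) at $v=\omega u$.

Write $T=T_RT'$ with $T_R=\mathsf L_1\cdots\mathsf L_R$, and mark quantities belonging to $T_R$ with a subscript $R$. Applying (\ref{qdet}) for $T_R$ to the second column of $T(\omega u)$, we find
\begin{align}
D_R(u)-B_R(u)E(u)&=\Theta_R\,\delta_R(u)\,B'(\omega u)B(\omega u)^{-1},\label{loc1}\\
A_R(u)E(u)-C_R(u)&=\Theta_R\,\delta_R(u)\,D'(\omega u)B(\omega u)^{-1}.\label{loc2}
\end{align}
Here $\delta_R$ is proportional to $\Pi$, while $B(\omega t_j)$ and $B_R(t_j)$ are invertible. By (\ref{loc1}) we may therefore replace $E$ by $B_R^{-1}D_R$ in the definition of $E_n$. So the $E_n$ are explicit matrices acting on the first $R$ bonds only. They do not depend on the rest of the row, and $\Theta_RE_n=\omega E_n\Theta_R$.

On the other hand, $E_n$ is the sum of the residues of $u^nE/\Pi$ at $0$, at $\infty$ and at the zeros of $\cC(u^N)$. We write $\Res$ for this sum. All these poles are simple. At $v=\infty$ the leading coefficient of $D(v)$ is a scalar, so (\ref{shift}) holds there too. Acting on $\langle b,z|$ with one mode after another, we obtain
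\begin{equation}
E_{n_1}\cdots E_{n_M}=\Res_{v_M}\cdots\Res_{v_1}\;
\prod_{i}\frac{v_i^{n_i}}{\Pi(v_i)}\prod_{i<j}\frac{\omega(v_j-v_i)}{v_j-\omega v_i}\;
\prod_iB(v_i)^{-1}\prod_iD(v_i).
\label{prod}
\end{equation}

\subsection{The product of two spins}

Let $F(v_1,\dots,v_R)$ be a polynomial of degree at most $R$ in each variable. We define the operator $[F]$ by expanding $F\prod_{i<j}(v_j-\omega v_i)$ and replacing each monomial $v_1^{n_1}\cdots v_R^{n_R}$ by $E_{n_1}\cdots E_{n_R}$. In (\ref{prod}) the denominators then cancel, leaving the Vandermonde product $\Delta(v)=\prod_{i<j}(v_j-v_i)$. Hence $[F]$ changes sign when two variables of $F$ are exchanged. Put
\begin{equation}
H_0=[v_1^0v_2^1\cdots v_R^{R-1}],\qquad H_1=[v_1^1v_2^2\cdots v_R^R].
\label{H}
\end{equation}

Now $A_R(u)=\sum_{i=0}^RA^{(i)}u^i$, with $A^{(0)}=y_1\cdots y_{2R}$ and $A^{(R)}=(-1)^R\Theta_R$, while $C_R$ has degree at most $R-1$. For $n<R$ the residues of $u^nC_R/\Pi$ add up to zero, so (\ref{loc2}) gives
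\begin{equation}
\sum_{i=0}^RA^{(i)}E_{n+i}=0,\qquad0\le n<R.
\end{equation}
It follows that $\sum_iA^{(i)}[v_1^iv_2^1\cdots v_R^{R-1}]=0$. By antisymmetry only $i=0$ and $i=R$ contribute, and we arrive at
\begin{equation}
\Theta_RH_1=y_1\cdots y_{2R}\,H_0.
\label{ratio}
\end{equation}
In Appendix \ref{app-H} we show that $H_0^N$ is a nonzero scalar. Since $\Theta_RH_0=\omega^RH_0\Theta_R$, we conclude that
\begin{equation}
\omega^{r(\sigma_R-\sigma_0)}=\Theta_R^{-r}=
\frac{\omega^{-Rr(r-1)/2}}{(y_1\cdots y_{2R})^r}\;\frac{H_1^rH_0^{N-r}}{H_0^N},\qquad0\le r\le N.
\label{spin}
\end{equation}

\subsection{General local operators}\label{sub-gen}

The algebra generated by the $E_n$ contains the Taylor coefficients of $E$ at each zero of $\Pi$, of all orders below the multiplicity of that zero. From (\ref{Lop}), $E(t_1)=\mu_1S_1/y_1$, so it contains $S_1$. By (\ref{ratio}) for one bond, it contains $Z_1$.

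Next take (\ref{loc1}) and (\ref{loc2}) for one bond and divide them by $\Theta_1\delta_1$. The quotient of the two right-hand sides is the current of $\mathsf L_2\cdots\mathsf L_L$. The algebra therefore contains the corresponding Taylor coefficients of this current at $t_3,\dots,t_{2R}$, the inverse of a matrix being a polynomial in that matrix. By induction it contains all $S_i$ and $Z_i$ with $i\le R$.

Thus every operator on the first $R$ bonds is a linear combination of products $E_{n_1}\cdots E_{n_M}$, with coefficients independent of $L$. Only products with $M$ divisible by $N$ can have a nonzero expectation value.

\section{The $L\to\infty$ Limit}\label{sec-lim}

From now on $k$ satisfies (\ref{range}), $M$ is a fixed multiple of $N$, and $L$ is large. We write $\eps=\e^{-cL}$, with $c>0$ small enough.

\subsection{Choice of contours}

Let $\alpha_o$ and $\bar\alpha_o$ be (\ref{alpha}) for one background bond, and put
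\begin{gather}
u_\vartheta=\Big(\frac{1+k'^2-2k'\cos\vartheta}{k^2}\Big)^{1/N},\label{uth}\\
\tau_o(u)=\exp\int_0^{2\pi}\frac{\dd\vartheta}{2\pi}\,\frac{1-w_o^2}{|\e^{\ii\vartheta}-w_o|^2}\log(u_\vartheta-u),\qquad
Y_o(u)=\frac{\omega\mu_o^2(t_o-u)^2}{\tau_o(u)\tau_o(\omega u)}.\label{tauo}
\end{gather}
The function $\tau_o$ is analytic and nonzero off the segment filled by the $u_\vartheta$, and behaves as $-u$ at infinity. We have $u_\vartheta^N-\zeta=(k'/k^2w)(1-w\e^{\ii\vartheta})(1-w\e^{-\ii\vartheta})$. For $|w|<1$, Poisson's formula therefore gives
\begin{equation}
\prod_{l=0}^{N-1}\tau_o(\omega^lu)=\alpha_o,\qquad
\frac{kw}{1-w^2}=\frac{k'}{k}\int_0^{2\pi}\frac{\dd\vartheta}{2\pi}\,\frac1{u_\vartheta^N-\zeta}.
\label{poisson}
\end{equation}
In Appendix \ref{app-Y} we prove that
\begin{equation}
|Y_o(u)|<1\quad\hbox{and}\quad|\bar\alpha_o/\alpha_o|<1\qquad\hbox{for }u^N\in[-\infty,0].
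\label{ineq}
\end{equation}
This is the only place where (\ref{range}) is used.

Let $\Omega$ be a smoothly bounded Jordan domain with closure in $\mathbb C\setminus(-\infty,0]$ and with no $\zeta_j$ on its boundary. We take it so large that it contains $\cS$ and all $u_\vartheta^N$, and that the inequalities (\ref{ineq}) hold whenever $u^N\notin\Omega$. By compactness the same domain can be used for all moduli between $k$ and $1$. Outside $\Omega$ we have $\bar\alpha/\alpha=O(\eps)$, so all $c_a$ lie in $\Omega$.

The set $\{v:v^N\in\Omega\}$ has $N$ components $\Omega_l=\omega^l\Omega_0$, with $1\in\Omega_0$. We write $\zeta=v^N$, and $\hat v\in\Omega_0$ for the principal $N$th root of $\zeta$. Let $\Gamma$ be the union of the $\partial\Omega_l$, and let $\|\cdot\|$ be the H\"older norm of exponent $\frac12$ on $\Gamma$. A H\"older function splits uniquely into an interior part, analytic inside the contour, and an exterior part, analytic outside and vanishing at infinity. By the Plemelj--Privalov theorem, both projections are bounded in this norm \cite{Mus}.

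\subsection{The eigenvalue}

Put $Y(u)=\delta(u)/[\tau(u)\tau(\omega u)]$. The left-hand side of (\ref{func}) is $\prod_l\tau(\omega^lu)$ times a fixed polynomial in the $Y(\omega^lu)$ with constant term $1$. We claim that
\begin{equation}
\hbox{all zeros of $\tau$ lie in $\Omega_0$},\qquad\|Y\|=O(\eps).
\label{claim}
\end{equation}

Call the parameters good if all zeros of $\tau$ lie in $\Omega_0$ and $\|Y\|<\eps_0$, where $\eps_0$ is a small constant independent of $L$. This is an open condition. For good parameters, $\Phi=\log(\tau/\tau_o^L)$ is analytic outside $\Omega_0$, with $\Phi(\infty)=O(\eps)$. The ratio $\alpha/\alpha_o^L$ does not depend on $L$ and has no zeros outside $\Omega$. So (\ref{func}) and (\ref{poisson}) bound $\|\sum_l\Phi(\omega^lu)\|$ uniformly in $L$. On $\partial\Omega_0$ the exterior part of this sum is $\Phi-\Phi(\infty)$, since the terms with $l\ne0$ are analytic in $\Omega_0$. Hence $\|\Phi\|$ is bounded, and (\ref{ineq}) gives $\|Y\|=O(\eps)$. For large $L$, goodness is therefore also a closed condition, and it implies (\ref{claim}).

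Now move all $\lambda_j$ linearly to $-1$, then move $\lambda_h$ to $-\frac12$, and then let $k$ increase to $1$. The bounds above are uniform along this path, and $\tau$ varies continuously because the Perron--Frobenius eigenvalue is simple. At the end of the path $\mu_o\to0$, and both $W_{oh}(n)$ and $\wb_{oh}(n)$ tend to $\delta_{n0}$. The vector $|\Psi\rangle$ then tends to the state with all $Z_i=1$, so that $\tau\to(1-u)^L$ and $Y\to0$. The end of the path is thus good, which proves (\ref{claim}).

Let $\rho(v)=K_{0,N}(v)$. From (\ref{func}) and (\ref{claim}) we obtain
\begin{equation}
\Big\|\frac{\tau\rho}{\alpha}-1\Big\|=O(\eps),\qquad
\frac{K_{l,l'}(\hat v)}{\prod_{l<i<l'}\tau(\omega^i\hat v)}=1+O(\eps)\quad\hbox{for }0\le l<l'\le N.
\label{Kest}
\end{equation}
The second ratio is analytic in $\Omega_0$, so its estimate holds throughout $\Omega_0$. In particular $\rho$ has no zeros there.

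\subsection{The eigenvectors}

By (\ref{sov}), the function $\langle z|\Psi\rangle$ is annihilated in each variable $z_a$ by the cyclic tridiagonal $N\times N$ matrix
\begin{equation}
(\mathsf M_aQ)(z)=\tau(z)Q(z)-d(z)Q(\omega z)-\frac{\delta(z/\omega)}{d(z/\omega)}\,Q(z/\omega),\qquad z^N=c_a.
\end{equation}
Its diagonal cofactors are the $\rho(z)$, and one of them is nonzero. So its kernel is one-dimensional, and $\langle z|\Psi\rangle\propto\prod_aQ(z_a)$. The adjugate of $\mathsf M_a$ has entries $Q(z')\tilde Q(z)$, where $\tilde Q$ is a left null vector. Each cofactor has two terms, one for each way around the cycle. This gives $\tilde Q(z)Q(z)=\rho(z)$ and, for $l<l'\le l+N$,
\begin{equation}
\tilde Q(\omega^lz)\,Q(\omega^{l'}z)\prod_{i=l}^{l'-1}d(\omega^iz)=
\cD(c_a)K_{l,l'}(z)+K_{l',l+N}(z)\prod_{i=l}^{l'-1}\delta(\omega^iz).
\label{cof}
\end{equation}

In our sector $\tau(u)-A(u)-D(u)$ vanishes at $u=0$ and has degree less than $L$. By interpolation it equals
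\begin{equation}
\sum_a\frac{uP_z(u)}{z_a(u-z_a)P_z'(z_a)}\,\mathsf M_a.
\end{equation}
The coefficient of $\mathsf M_a$, multiplied by $\Delta(z)\,z_1\cdots z_{L-1}$, does not depend on $z_a$. Hence
\begin{equation}
\sum_z\Delta(z)\prod_az_a\tilde Q(z_a)\,\langle z|
\label{left}
\end{equation}
is a left eigenvector. The kernel of $\langle\Psi|$ is an invariant complement to $|\Psi\rangle$. It contains no common eigenvector with eigenvalue $\tau(u)$, since we have just seen that such a vector is unique. This eigenvalue is therefore algebraically simple, and (\ref{left}) is proportional to $\langle\Psi|$.

Let $\mathbb E$ denote the normalized sum over $z$ with weight $\Delta(z)\prod_az_a\rho(z_a)$. Its normalization, which is nonzero, is the determinant of $\mathsf G_{an}=\sum_{z^N=c_a}z^{n+1}\rho(z)$, with $0\le n\le L-2$. We use the Cauchy--Vandermonde identity
\begin{equation}
\frac{\Delta(z)\Delta(v)}{\prod_{i=1}^MP_z(v_i)}=
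\pm\det\Big[1,z_a,\dots,z_a^{L-2-M},\frac1{v_1-z_a},\dots,\frac1{v_M-z_a}\Big]_{a=1}^{L-1}.
\end{equation}
Summing row by row and multiplying by $\mathsf G^{-1}$, we reduce the determinant to size $M$:
\begin{gather}
\Delta(v)\;\mathbb E\prod_{i=1}^M\frac1{P_z(v_i)}=\det[\varphi_m(v_i)]_{i,m=1}^M,\label{det}\\
\varphi_m(v)=\sum_a(\mathsf G^{-1})_{L-1-m,\,a}\sum_{z^N=c_a}\frac{z\rho(z)}{v-z}=v^{m-L}+O(v^{-L}).\label{phi}
\end{gather}
The sign in (\ref{det}) is fixed by the behavior for large $v_i$.

\subsection{The functions $\varphi_m$}\label{sub-phi}

Let $\varphi$ be a linear combination of $\varphi_1,\dots,\varphi_M$, and put $\gamma=\tau\varphi$. Let $f$ be the polynomial with $f(0)=0$ for which $\gamma-f$ is bounded at infinity. We define
\begin{equation}
\eta(\zeta)=\frac{\cC(\zeta)\varphi(\hat v)}{\rho(\hat v)},\qquad
\xi(v)=\tau(v)\Big[\varphi(v)-\frac{\rho(v)\eta(\zeta)}{\cC(\zeta)}\Big].
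\label{xieta}
\end{equation}
For each $a$, the residues of $\varphi$ are proportional to $z\rho(z)$. Hence $\xi$ and $\eta$ are analytic for $\zeta\in\Omega$. Also $\xi=0$ on $\Omega_0$. On $\Gamma$, equations (\ref{CD}) and (\ref{Kest}) give
\begin{equation}
\xi\simeq\gamma(v)-\gamma(\hat v),\qquad\eta\simeq\frac{kw}{1-w^2}\,\gamma(\hat v),
\label{approx}
\end{equation}
where $\simeq$ means equality up to $O(\eps\|\gamma\|)$ in norm.

The first relation implies $\gamma(\omega v)-\gamma(v)\simeq\xi(\omega v)-\xi(v)$. Taking exterior parts, we see that $\gamma-f$ is invariant under $v\to\omega v$ to this accuracy. Averaging over these rotations, we get $\gamma\simeq f+\bar\gamma(\zeta)$, with $\bar\gamma$ analytic and bounded outside $\Omega$.

In the second relation, $kw\bar\gamma/(1-w^2)$ is then purely exterior and $\eta$ is purely interior. Both are thus determined by splitting $kwf(\hat v)/(1-w^2)$. It follows that $\|\gamma\|\le\hbox{const}\,(\|f\|+\eps\|\gamma\|)$, so $\|\gamma\|$ is bounded for fixed $f$. Using (\ref{poisson}), we find
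\begin{equation}
\xi=f(v)-f(\hat v)+O(\eps),\qquad
\eta=-\frac{k'}k\int_0^{2\pi}\frac{\dd\vartheta}{2\pi}\,\frac{f(\hat v)-f(u_\vartheta)}{\zeta-u_\vartheta^N}+O(\eps),
\label{limxi}
\end{equation}
uniformly for $\zeta\in\Omega$. The same holds on any larger domain of this kind.

The map $\varphi\mapsto f$ is triangular, with diagonal entries $\tau_\infty$. Let $\bphi,\bxi,\bet$ be the row vectors corresponding to $f=(v,v^2,\dots,v^M)$. The right-hand side of (\ref{det}) is then $\tau_\infty^M\det[\bphi(v_i)]$.

\subsection{The sum over strings}\label{sub-str}

We now take the expectation value of (\ref{prod}), at first omitting the residues at $0$ and $\infty$. Let $\tilde d(v)$ be constant near each zero $z$ of $\cC(v^N)$, with value $d(z)Q(\omega z)/Q(z)$.\footnote{If some $Q(z)$ vanishes, we first perturb $Q$ and the polynomial $\rho$, keeping $\rho=\tilde QQ$ at the points $z$. The steps from (\ref{det}) to (\ref{phi}), the definitions (\ref{xieta}) and the expansion (\ref{strings}) do not use that $Q$ is a null vector. The residues of $\chi_I$ are continuous in $Q$, so the perturbation can then be removed.} At the residues, $\langle z|\prod_iD(v_i)|\Psi\rangle=\langle z|\Psi\rangle\prod_i\tilde d(v_i)$. By (\ref{det}), this part of the expectation value is $\omega^{M(M-1)/2}(\tau_\infty/b)^M$ times
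\begin{equation}
\mathcal J=\oint\prod_{i=1}^M\frac{v_i^{n_i-1}\dd v_i}{2\pi\ii}\;
\frac{\det\big[\kappa(v_i)\big(\bxi(v_i)+\chi(v_i)\bet(v_i^N)\big)\big]}{\prod_{i<j}(v_j-\omega v_i)}.
\label{J}
\end{equation}
Here $v_i^N$ runs over small circles around the $c_a$, with radii increasing with $i$, and
\begin{equation}
\kappa=\frac{\tilde d}{\Pi\,\tilde\tau},\qquad\chi=\frac{\tilde\tau\rho}{\cC},
\end{equation}
where $\tilde\tau=1$ on $\Omega_0$ and $\tilde\tau=\tau$ on the other $\Omega_l$.

In Appendix \ref{app-S} we show that any integral of the form (\ref{J}) can be rewritten as
\begin{equation}
\mathcal J=\sum_{\mathbf I}\oint G_{\mathbf I}(s_1,\dots,s_n)\prod_{\beta=1}^n\chi_{I_\beta}(s_\beta)\,\frac{\dd s_\beta}{2\pi\ii},\qquad
\chi_I(\zeta)=\chi(\omega^l\hat v)\prod_{i\in I}\kappa(\omega^i\hat v).
\label{strings}
\end{equation}
The sum is over sequences $\mathbf I=(I_1,\dots,I_n)$ of integer intervals $I=[l,l')\subset[0,N)$ of total length $M$. All $s_\beta$ run over the innermost contour in the $\zeta$-plane. The kernels $G_{\mathbf I}$ are analytic on $\Omega^n$ and do not involve $\kappa$ or $\chi$. They are continuous and multilinear in the components of $(\bxi,\bet)$, so they converge by (\ref{limxi}).

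Since $G_{\mathbf I}$ is analytic, only the residues of $\chi_I$ at the $c_a$ matter. Let $\Pi_I=\prod_{i\in I}\Pi(\omega^i\hat v)$. By (\ref{cof}), these residues are the same as those of
\begin{equation}
\frac{\cD}{\cC\,\Pi_I}\cdot\frac{K_{l,l'}(\hat v)}{\prod_{l<i<l'}\tau(\omega^i\hat v)}
+\frac{K_{l',l+N}(\hat v)\prod_{i\in I}\delta(\omega^i\hat v)}{\cC\,\Pi_I\prod_{l<i<l'}\tau(\omega^i\hat v)}.
\label{two}
\end{equation}
The second term has no other poles in $\Omega$, because $\Pi$ divides $\delta$. We may thus integrate it over $\partial\Omega$. There it is $\prod_{i\in I}Y(\omega^i\hat v)$ times a bounded factor, and hence $O(\eps)$.

In the first term, the second factor is $1+O(\eps)$ throughout $\Omega$. We write the sum of residues at the $c_a$ as an integral over $\partial\Omega$ minus the residues at the $\zeta_j$ inside. By (\ref{CD}),
\begin{equation}
\cD/\cC=(k'-w)/k+\bar\alpha/\cC.
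\end{equation}
The last term is $O(\eps)$ on $\partial\Omega$, and it contributes nothing at the $\zeta_j$, where $\Pi_I$ divides $\bar\alpha$. What remains combines into an integral around $\cS$, from which the constant $k'/k$ drops out.

Thus, up to $O(\eps)$, we may replace $\chi_I$ by $-w/(k\Pi_I)$, integrated around $\cS$. We now read (\ref{strings}) backwards. The limit of $\mathcal J$ is again (\ref{J}), with nested contours around $\cS$, with $\kappa=1/\Pi$ and $\chi=-w/k$, and with the limits (\ref{limxi}) for $\bxi$ and $\bet$.

\subsection{The poles at $0$ and $\infty$, and the result}

Suppose that in (\ref{prod}) we take $m_0$ residues at $0$ and $m_\infty$ residues at $\infty$. The pair factors involving these variables reduce to $1$ or $\omega$. Each such residue produces $D(0)$ or the leading coefficient of $D$, and both have modulus $\prod_j|\mu_j|=O(\eps)$.

The average in (\ref{det}) now has $M-m_\infty$ variables, of which $m_0$ tend to $0$. In that limit, $m_0$ rows of the determinant become Taylor coefficients of $\bphi$ at $0$, and each remaining variable acquires a factor $v_i^{-m_0}$. Since $|\tau(0)|\to1$, we may use instead the Taylor coefficients of $\tau\bphi$, which are bounded by subsection \ref{sub-phi}. Expanding along these rows leaves integrals of the type (\ref{J}) with fewer variables, and these are bounded by subsection \ref{sub-str}. All such terms are therefore $O(\eps)$.

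Finally, $(\tau_\infty/b)^N\to k/k'$ by (\ref{bN}). To state the outcome, we introduce
\begin{equation}
\psi_m(v)=v^m-\hat v^m+\frac{k'}{k^2}\,w(v^N)\int_0^{2\pi}\frac{\dd\vartheta}{2\pi}\,
\frac{\hat v^m-u_\vartheta^m}{\hat v^N-u_\vartheta^N},
\label{psi}
\end{equation}
with $w$ and $u_\vartheta$ given by (\ref{wdef}) and (\ref{uth}), and $\hat v$ the principal $N$th root of $v^N$. Let $\Gamma_1,\Gamma_2,\dots$ be positively oriented Jordan curves in $\mathbb C\setminus(-\infty,0]$, each inside the next, which surround $\cS$ but none of $\zeta_1,\dots,\zeta_{2R}$. By $v^N\in\Gamma_i$ we mean that $v$ runs over all $N$ closed curves lying above $\Gamma_i$. We have proved the following.

\medskip\noindent\textbf{Theorem 1.} \emph{Assume (\ref{range}) and (\ref{phys}). Every operator on the first $R$ bonds is a linear combination of products of the matrices $E_n$. The expectation value of a product of $M$ of them vanishes unless $N$ divides $M$, in which case}
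\begin{multline}
\lim_{L\to\infty}\langle E_{n_1}\cdots E_{n_M}\rangle_L=\omega^{M(M-1)/2}\Big(\frac k{k'}\Big)^{M/N}\\
\times\oint_{v_i^N\in\Gamma_i}\prod_{i=1}^M\frac{v_i^{n_i-1}\dd v_i}{2\pi\ii\,\Pi(v_i)}\;
\frac{\det[\psi_m(v_i)]_{i,m=1}^M}{\prod_{i<j}(v_j-\omega v_i)}.
\label{main}
\end{multline}
\emph{The convergence is exponentially fast, and the limit depends on no rapidities other than $p_1,\dots,p_{2R}$.}

\section{The Pair Correlation Function}\label{sec-pair}

\subsection{The universal function $g^{(r)}_{2R}$}

We substitute (\ref{H}) and (\ref{spin}) into (\ref{main}). There are $M=NR$ variables, which fall into $N$ blocks $v_a=(v_{a1},\dots,v_{aR})$, one for each factor $H_0$ or $H_1$. Within a block the denominators cancel, so its contours may be taken equal. The determinant is antisymmetric, so $\prod_iv_{ai}^{i-1}$ may be replaced by $\Delta(v_a)/R!$. We are led to the integrals
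\begin{multline}
\mathcal I_r=\oint_{v_{ai}^N\in\Gamma_a}\;\prod_{a=1}^N\prod_{i=1}^R\frac{\dd v_{ai}}{2\pi\ii\,v_{ai}\prod_{j=1}^{2R}(t_j-v_{ai})}\;
\prod_{a=1}^r\prod_{i=1}^Rv_{ai}\\
\times\frac{\prod_a\Delta(v_a)}{\prod_{a<b}\prod_{i,j}(v_{bj}-\omega v_{ai})}\;\det[\psi_m(v_{ai})],
\label{Ir}
\end{multline}
where the determinant has rows $(a,i)$ and columns $m=1,\dots,NR$. This gives our main result.

\medskip\noindent\textbf{Theorem 2.} \emph{Assume (\ref{range}) and (\ref{phys}). For $0\le r\le N$, the correlation of two spins separated by the rapidity lines $p_1,\dots,p_{2R}$ is}
\begin{equation}
g^{(r)}_{2R}(p_1,\dots,p_{2R})\equiv\lim_{L\to\infty}\big\langle\omega^{r(\sigma_R-\sigma_0)}\big\rangle_L
=\frac{\omega^{-Rr(r-1)/2}}{(y_1\cdots y_{2R})^r}\;\frac{\mathcal I_r}{\mathcal I_0}.
\label{pair}
\end{equation}

\medskip The denominator is elementary. By (\ref{HN}) it is
\begin{equation}
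\mathcal I_0=\pm(R!)^N\,k'^R\Big(\frac{k^2}{k'}\Big)^{R^2}\prod_{j=1}^{2R}\frac{w_j^R}{1-k'w_j}\prod_{i<j}\frac1{1-w_iw_j}.
\end{equation}
The right-hand side of (\ref{pair}) is manifestly symmetric in the rapidities, as $Z$-invariance requires. It is real-analytic in the rapidities, which may coincide, and in $k$ on all of $(0,1)$.

\subsection{The square lattice}\label{sub-square}

Consider now the homogeneous square lattice with weights $W_{pq}$ and $\wb_{pq}$, where $0<\lambda_q-\lambda_p<1$. By (\ref{cross}) we may relabel the rapidities so that $\lambda_p\le-1<\lambda_q$. We then take $\lambda_q<\lambda_h<\lambda_p+1$.

Let one row contain $n$ steps $p$ followed by $n$ steps $q$, and let another contain them in the opposite order. We join the half-cylinder below the first row to the half-cylinder above the second by an $n\times n$ patch of the square lattice. By the star-triangle equation, adding a rhombus to a row intertwines the two transfer matrices. Having positive weights, it maps Perron--Frobenius vectors to Perron--Frobenius vectors.

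Let $X$ be a function of the spin differences in a smaller parallelogram of the patch, with spins at its left and right corners. Let $\mathsf R$ be the matrix of weights of this parallelogram, and $\mathsf R_X$ the same matrix with $X$ inserted. The matrix $\mathsf R$ is invertible, since neither $W_{pq}$ nor the Fourier transform of $\wb_{pq}$ has zeros; the latter follows from its product form in \cite{AP} and $w_pw_q\ne1$. The expectation value of $X$ is then $\langle\mathsf R_X\mathsf R^{-1}\rangle_L$, taken in a row along the lower boundary of the parallelogram.

By Theorem 1 this has a limit, which depends neither on $n$ nor on the position in the patch. These limits are consistent probability distributions, and they inherit the Gibbs property from the cylinder. They define a translation-invariant and $\mathbb Z_N$-invariant Gibbs measure $\mathbb P_{pq}$ of the square lattice, all of whose local expectation values are finite sums of the integrals (\ref{main}).

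Two spins at relative position $m\mathbf e_p+m'\mathbf e_q$, with $m,m'\ge0$, lie in a common row. Appendix \ref{app-X} treats the position $m\mathbf e_p-m'\mathbf e_q$. Together they give, in the state $\mathbb P_{pq}$ and for $m+m'=2R$,
\begin{equation}
\big\langle\omega^{r(\sigma_{m\mathbf e_p\pm m'\mathbf e_q}-\sigma_0)}\big\rangle
=g^{(r)}_{2R}(\underbrace{p,\dots,p}_{m},\underbrace{q_\pm,\dots,q_\pm}_{m'}),
\label{square}
\end{equation}
where $q_+=q$ and $\lambda_{q_-}=\lambda_q-1$. For the lower sign, the arc $\cS$ is drawn with $-1<\lambda_h<\lambda_q$. Up to exchanging the two spins, this covers every pair of sites.

\subsection{Special cases}

For $N=3$ and $\lambda_q-\lambda_p=\frac12$, the weights tend as $k\to0$ to those of the isotropic critical three-state Potts model. That model has a unique Gibbs measure \cite{DST}, so $\mathbb P_{pq}$ converges to it. Its lattice correlations at any distance are therefore the $k\to0$ limits of (\ref{square}).

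As a check, take $R=r=1$ and $p_1=p_2=o$, and expand (\ref{pair}) for small $k'$ using (\ref{strings}). For $N=2$ the terms with one and with two strings each contribute $-k'^2/8$. The result $1-k'^2/4+O(k'^4)$ agrees with the known diagonal Ising correlation $(2/\pi)\mathrm E(k')$, where $\mathrm E$ is the complete elliptic integral. For $N=3$ each contributes $-k'^2/9$. The result $1-2k'^2/9+O(k'^4)$ agrees to this order with the squared order parameter $k^{4/9}$, as expected when only isolated spins are flipped.

\section{Discussion}\label{sec-dis}

The curve of high genus plays a small part in the answer. Apart from the prefactor in (\ref{pair}), the rapidities enter only through the polynomial $\Pi$ and the position of the cut. The integrand involves just one square root and one $N$th root.

The restriction (\ref{range}) for $N\ge5$ is a real limitation of our proof. Formula (\ref{logY}) shows that the first inequality in (\ref{ineq}) fails for small $k$ as soon as $N\ge5$. We expect that the large terms then cancel and that (\ref{pair}) holds for all $0<k<1$. This would follow if the correlations were known to be analytic in $k$. We have also not addressed whether other boundary conditions lead to the same state $\mathbb P_{pq}$.

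Two limits of (\ref{pair}) remain to be worked out. For $R\to\infty$ it should yield the correlation length and, near $k=0$, the scaling functions of the deformed parafermionic theories. For $N\to\infty$ with $r/N$ fixed it should yield the correlations of the integer-spin model of \cite{AP}. In both limits the number of integrations diverges, and (\ref{strings}) may be the better starting point.

\appendix
\section{Derivation of (\ref{ineq})}\label{app-Y}

In this appendix $w$ is the branch with $|w|\le1$. We put $a=\pi/N$, $u=t_o\e^s$ and
\begin{equation}
\ell(\zeta)=\log\Big|\frac{\alpha_o}{\bar\alpha_o}\Big|=2\log\Big|\frac{1-ww_o}{w-w_o}\Big|,\qquad
\ell_\infty=\ell(0)=\ell(\infty)=\log\frac{1+k}{1-k}.
\end{equation}
The negative axis corresponds to $0<w<k'$, an interval containing $w_o$. Hence $\ell\ge\ell_\infty$ for $\zeta\le0$, which is the second inequality, and $0\le\ell\le\ell_\infty$ for $\zeta\ge0$.

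Let $\tilde Y$ equal $Y_o\alpha_o/\bar\alpha_o$ in the sector $|\Im s|<a$, and $Y_o$ outside it. It is analytic and nonzero in both regions. By (\ref{poisson}), $Y_o\alpha_o$ is analytic across the two rays separating them. Since $\alpha_o$ and $\bar\alpha_o$ are exchanged across the cut, $\log\tilde Y$ jumps by $\ell$ on entering the sector. With $Y_o(\infty)=\mu_o^2=\e^{-\ell_\infty/N}$, Cauchy's formula gives
\begin{equation}
\log\tilde Y=\frac{\sin a}{2\pi}\int_{-\infty}^\infty\frac{\ell(\e^{Nx})\,\dd x}{\cosh(s-x)-\cos a}.
\label{logY}
\end{equation}
The kernel has integral $1-1/N$ inside the sector and $-1/N$ outside.

We must consider $\Im s=2la$ for $0\le l<N$; at $u=0$ and $u=\infty$ we have $Y_o=\mu_o^2<1$. For $l=0$ the kernel is positive, so
\begin{equation}
\log|Y_o|\le(1-1/N)\,\ell_\infty-\ell(u^N)\le-\ell_\infty/N.
\end{equation}
For $l\ne0$ and $N\le4$ we have $\cos2la\le0$. The kernel then has negative real part, so that $|Y_o|<1$ for all $k$.

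For $l\ne0$ and $N\ge5$ we use $|\cosh(s-x)-\cos a|\ge\cos a-\cos2a$. We also have $\ell_\infty-\ell(\e^y)=2\log|(1+\e^y)/\alpha_o|$. By (\ref{poisson}) and $\alpha_o(0)=1$, this is an average over $y'=N\log u_\vartheta$ of
\[
2\log\big|\cosh\tfrac12y\,/\sinh\tfrac12(y-y')\big|,
\]
whose principal value integral over $y$ is $\pi^2-y'^2\le\pi^2$. Therefore
\begin{equation}
N\log|Y_o|\le-\ell_\infty+\frac{\pi\sin a}{2(\cos a-\cos2a)}\le-\ell_\infty+\frac{\pi}{2\sin(3a/2)}<-\ell_\infty+\frac{2N}5.
\end{equation}
This is negative for $k>\tanh(N/5)$.

\section{Details of the String Expansion}\label{app-S}

Let $O_1,\dots,O_M$ be finite unions of Jordan domains in $\Omega$, each with closure inside the next. In (\ref{J}) let $v_i^N\in\partial O_i$. We assume that $\kappa$ is analytic for $v^N\in\overline O_M$ and $\chi$ for $v^N\in\overline O_M\setminus O_1$. The vectors $\bxi$ and $\bet$ are analytic for $v^N\in\Omega$, with $\bxi=0$ on $\Omega_0$. The number $M$ and the monomial $F=\prod_iv_i^{n_i-1}$ are arbitrary.

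Given $\mathbf I$, the $\beta$th string consists of the points $\omega^is_\beta^{1/N}$ with $i\in I_\beta$. A labelling assigns $v_1,\dots,v_M$ to these points, with labels increasing along each string. We define
\begin{equation}
G_{\mathbf I}=\frac1{n!}\prod_\beta\frac{\omega^{l_\beta}s_\beta^{1/N}}{Ns_\beta}
\sum_{\rm labellings}\frac{F(v)\,\det[\mathbf r_1,\dots,\mathbf r_M]}{\prod'_{i<j}(v_j-\omega v_i)}.
\label{G}
\end{equation}
The prime omits consecutive points of a string. The row $\mathbf r_i$ is $\bet(v_i^N)$ if $v_i$ is the first point of a string, and $\bxi(v_i)$ otherwise.

We first show that $G_{\mathbf I}$ is analytic. Put the rows in a fixed order, so that the sum in (\ref{G}) is one determinant times a rational function $V$ of the first points. In $V$ replace $\omega$ by an indeterminate $\varpi$, both in the factors and in the spacing of the strings. Let $P$ be the antisymmetrization of $F\prod_{i<j}(v_i-\varpi v_j)$ divided by $\Delta(v)$. It is a symmetric Laurent polynomial. On the strings, assignments that are not increasing contribute zero to it. Evaluating the products within each string, we find
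\begin{equation}
V\doteq\frac{P}{\prod_\beta[\,|I_\beta|\,]!}\;\prod\frac{v-v'}{(v-\varpi v')(v'-\varpi v)},\qquad
[m]!=\prod_{i=1}^m\frac{1-\varpi^i}{1-\varpi}.
\label{V}
\end{equation}
The product is over pairs of points in different strings. The sign $\doteq$ omits a Laurent monomial and a function of $\varpi$ that is finite and nonzero at $\omega$. Let $\nu$ be the number of strings of length $N$. For generic first points, $V$ is finite at $\varpi=\omega$. Hence the restriction of $P$ to the strings is divisible by $(\varpi-\omega)^\nu$, and the first factor of (\ref{V}) tends to a Laurent polynomial.

The only possible poles of $G_{\mathbf I}$ are thus at $s_\beta=s_{\beta'}$. Let the two intervals be $I=[l,l')$ and $J=[j,j')$, with $l\le j$. We write $\{\cdot\}$ for the indicator of a statement, and read membership modulo $N$. The product in (\ref{V}) has a pole of order
\begin{equation}
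|I\cap J|+\{l'\in J\}+\{j'\in I\}-\{l\in J\}-\{j\in I\}.
\end{equation}
In the determinant the two rows $\bet$ coincide, as do the rows $\bxi$ at common points that are first in neither string. It therefore has a zero of order at least
\begin{equation}
1+|I\cap J|-\{l\in J\}-\{j\in I\}+\{l=j\}.
\end{equation}
The pole exceeds this zero only if $l'\in J$, $j'\in I$ and $l\ne j$, and then by one order. This means $I=[0,l')$ and $J=[j,N)$ with $0<j\le l'<N$. In that case, set the first point of $J$ equal to $\varpi^j$ times that of $I$. The points regroup into the strings $[0,N)$ and $[j,l')$, so that $P$ is divisible by $(\varpi-\omega)^{\nu+1}$. The first factor of (\ref{V}) then supplies the missing zero.

So $G_{\mathbf I}$ is analytic on $\Omega^n$. Its continuity in $(\bxi,\bet)$ follows from the maximum principle, applied with the $s_\beta$ on disjoint nested curves.

We now prove (\ref{strings}) by treating $v_1,v_2,\dots$ in turn. Suppose that the integral over $v_1,\dots,v_{j-1}$ has been written as a sum over labelled strings, with all $s_\beta\in\partial O_1$. The factors coupling these variables to the later ones are symmetric and analytic, so the argument above shows that the kernels have no poles at this stage either. We may therefore take the $s_\beta$ distinct. The poles at $v_j=\omega v_i$, $i<j$, are then simple. Row $j$ has two terms.

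For the term $\kappa\bxi$ we evaluate the integral over $v_j$ by residues. The residue at $\omega v_i$ vanishes if $v_i$ already has a successor, since two rows are then equal. It also vanishes if $\omega v_i\in\Omega_0$. The other residues lengthen one string by one point, keeping it within $[0,N)$.

For the term $\kappa\chi\bet$, each of these poles is cancelled by two equal rows $\bet$. We may shrink the contour to $\partial O_1$, and this starts a new string in each $\Omega_l$.

The two terms together produce every labelled configuration with $j$ points exactly once. The factor $1/n!$ in (\ref{G}) accounts for the ordering of the strings, and (\ref{strings}) follows.

\section{The Constant $H_0^N$}\label{app-H}

Since the $E_n$ do not depend on $L$, we may take $L=R$, with generic rapidities. By (\ref{prod}),
\begin{equation}
H_0=\frac{\omega^{R(R-1)/2}}{R!}\Res_{v_R}\cdots\Res_{v_1}\frac{\Delta(v)^2}{\prod_i\Pi(v_i)}\prod_iB(v_i)^{-1}\prod_iD(v_i).
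\label{H0}
\end{equation}
There is no residue at infinity. Acting on $\langle b,z|$, the $v_i$ must be the $R$ distinct zeros $z_0=0,z_1,\dots,z_{R-1}$ of the eigenvalue of $B$. Thus
\begin{equation}
\langle b,z|H_0=\pm\omega^{R(R-1)/2}\,b^{-R}\,\langle b,z|\prod_{a=0}^{R-1}\frac{D(z_a)}{\Pi(z_a)}.
\end{equation}
Each application multiplies all $z_a$ by $\omega$ and $b$ by $\omega^{-R}$. After $N$ steps we obtain, with $c_0=0$, the scalar
\begin{equation}
H_0^N=\pm b^{-NR}\prod_{a=0}^{R-1}\frac{\cD(c_a)}{\prod_j(\zeta_j-c_a)}.
\end{equation}
Up to sign, this is (\ref{H0}) with $\omega,B,D,t_j$ replaced by $1,\cB,\cD,\zeta_j$. We evaluate that expression at the poles $\zeta_j$ instead, where $\cD/\cB=kw_j/(1-k'w_j)$ by (\ref{CD}). The result is the Laplace expansion of
\begin{equation}
\pm\det\Big[\zeta_j^i,\ \frac{kw_j\,\zeta_j^i}{1-k'w_j}\Big]_{1\le j\le2R,\;0\le i<R}\Big/\Delta(\zeta).
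\end{equation}
After row $j$ is multiplied by $1-k'w_j$, column operations reduce the determinant to a Vandermonde determinant in $w_j^{1-R},\dots,w_j^R$. Using $k^2w_iw_j(\zeta_i-\zeta_j)=k'(w_i-w_j)(1-w_iw_j)$, we find
\begin{equation}
H_0^N=\pm k^R\Big(\frac{k^2}{k'}\Big)^{R^2}\prod_{j=1}^{2R}\frac{w_j^R}{1-k'w_j}\prod_{i<j}\frac1{1-w_iw_j}.
\label{HN}
\end{equation}
By continuity this holds for all rapidities satisfying (\ref{phys}), and it never vanishes.

\section{Verification of (\ref{square}) for the Lower Sign}\label{app-X}

Let $\lambda_{q'}$ be slightly larger than $\lambda_q-1$, and take $\lambda_q<\lambda_h<\lambda_{q'}+1$. As in subsection \ref{sub-square}, insert into the cylinder a hexagon with sides $n\mathbf e_{q'}$, $n\mathbf e_p$, $n\mathbf e_q$, with $n$ even, and let $L\to\infty$.

The hexagon can be tiled by three parallelograms in two ways. The $(p,q)$ parallelogram lies above the $(q',p)$ parallelogram in one tiling and below it in the other. By Theorem 1, the spins in these two parallelograms have the laws $\mathbb P_{pq}$ and $\mathbb P_{q'p}$, the latter being constructed in the same way from $q'$ and $p$. By the star-triangle equation, the law of the spins on the perimeter is the same for both tilings.

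Now let $q'\to q_-$, along a sequence for which the law on the perimeter converges. The $(q',q)$ parallelogram collapses onto one side of the hexagon. Its weights become $W_{q'q}(m)=\delta_{m0}$ and $\wb_{q'q}(m)=1$, so each of its spins is simply tied to one spin of the perimeter. By (\ref{cross}), both tilings turn into the same $2n\times n$ patch of the square lattice, with the same boundary law. Comparing their upper halves, we see that $\mathbb P_{q'p}\to\mathbb P_{pq}$.

In $\mathbb P_{q'p}$, two spins at relative position $m\mathbf e_p+m'\mathbf e_{q'}$ lie in a common row, so their correlation is given by (\ref{pair}). This expression is continuous at $q'=q_-$, and $\mathbf e_{q_-}=-\mathbf e_q$. This completes the proof of (\ref{square}).

\end{document}
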